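# Global rigidity of lattice actions on nilmanifolds: no lifting hypothesis, zero weights, and rank-one factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that every smooth action of a higher-rank lattice on an infranilmanifold that contains an Anosov diffeomorphism is smoothly conjugate to an affine action. We assume neither a lift to the universal cover nor an invariant measure, and we allow lattices such as $\mathrm{SL}_2(\mathbb Z[\sqrt2])$. For continuous actions we construct a semiconjugacy to an affine action without a lift, an invariant measure or a hyperbolic element. When all simple factors have rank at least two, it suffices that the linear data have no nonzero bounded orbit. The main tool is a vanishing theorem for first cohomology with twisted coefficients in an arbitrary Banach space.

## 1. Introduction

### 1.1 Previous results

Let $M=N/\Lambda$ be a compact nilmanifold. Let $\Gamma$ be a lattice in a connected semisimple Lie group with finite centre whose noncompact simple factors all have real rank at least two. Brown, Rodriguez Hertz and Wang [BRW, Theorems 1.3 and 1.7] proved two theorems about actions of $\Gamma$ on $M$ *that lift to $N$*.

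* If the linear data contain a hyperbolic element, then on a finite-index subgroup the action is semiconjugate to its linear data.
* If the action is $C^\infty$ and contains an Anosov diffeomorphism, this semiconjugacy is a $C^\infty$ conjugacy.

They obtain the lift, on a finite-index subgroup, when certain second cohomology groups vanish (for example, for cocompact $\Gamma$) and for measure-preserving Anosov actions.

The other general results that I know assume an invariant measure.

* Margulis–Qian [MQ] and Fisher–Whyte [FW] obtain semiconjugacies for weakly hyperbolic linear data. They assume a lift and an invariant measure of full support.
* Lee [Le] proves smooth rigidity of Anosov actions when rank-one factors are allowed. He assumes a lift and a fully supported invariant measure with an irreducibility property, and expects that the extra assumptions can be removed.
* Lee and Maldonado [LM] classify *volume-preserving* Anosov actions of lattices in higher-rank *simple* groups on arbitrary closed manifolds. They ask whether an invariant volume always exists. Brown and Lee removed the volume hypothesis for lattices in $\mathrm{SL}_n(\mathbb R)$, $n\ge4$, acting in dimension $n$; see [LM, §1.1].

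### 1.2 Results

Throughout, $G$ is the group of real points of a simply connected semisimple real algebraic group, and $G$ has no compact factors. A **higher-rank lattice** is a group $\Gamma$ with a homomorphism $\Gamma\to G$ that has finite kernel and whose image is a lattice projecting densely to every rank-one factor. We suppress this homomorphism from the notation.

This class contains all irreducible lattices when $\operatorname{rank}_{\mathbb R}G\ge2$. It is closed under products, finite-index subgroups and extensions with finite kernel. A lattice $\Gamma_1$ as in §1.1 maps with finite kernel to an adjoint group $G/Z(G)$. It is therefore a quotient of the higher-rank lattice $\Gamma_1\times_{G/Z(G)}G$, and our results apply to it.

Let $\rho$ be a finite-dimensional real representation of $\Gamma$. By Margulis superrigidity ([Mar]; see [BRW, §6.1]), on a finite-index subgroup $\Gamma_0$ we have
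$$\rho(\gamma)=\pi(\gamma)\kappa(\gamma).\tag{1.1}$$
Here $\pi$ is a representation of $G$, and $\kappa$ is a representation of $\Gamma_0$ with relatively compact image commuting with $\pi(G)$. We say that $\rho$ is **of higher rank** if no irreducible constituent of $\pi_{\mathbb C}$ is trivial or factors through a single rank-one factor of $G$.

The vectors with bounded $\Gamma$-orbit are exactly the $\pi(G)$-fixed vectors. Indeed, they form a subspace with a $\pi(\Gamma_0)$-invariant inner product, and both are $G$-invariant by Borel density. Hence, *if $G$ has no rank-one factor, $\rho$ is of higher rank if and only if no nonzero vector has a bounded orbit.*

Let $N=N^1\supset N^2\supset\cdots$ be the lower central series, and put $V_i=N^i/N^{i+1}$. Let $X$ be a connected finite CW complex, and let $\tau:X\to M$ be continuous and surjective on $\pi_1$. An action on $X$ that preserves the normal subgroup $\ker\tau_*$ gives a homomorphism $\Gamma\to\operatorname{Out}(\Lambda)$. Inner automorphisms act trivially on $V_i$, so we obtain representations $\rho_i$ of $\Gamma$ on $V_i$. These are the **linear data**. The main case is $X=M$ and $\tau=\mathrm{id}$.

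An *affine map* of $M$ is an automorphism composed with a left translation.

**Theorem A.** *Let $\alpha$ be an action of a higher-rank lattice $\Gamma$ on $X$ by homeomorphisms preserving $\ker\tau_*$. Suppose every $\rho_i$ is of higher rank. Then there are an affine action $\alpha_0$ of $\Gamma$ on $M$ and a continuous map $h:X\to M$, homotopic to $\tau$, with*
$$h\circ\alpha(\gamma)=\alpha_0(\gamma)\circ h\qquad\text{for all }\gamma\in\Gamma .$$
*They can be chosen so that, on a finite-index subgroup, $\alpha_0$ acts by automorphisms and $\alpha$ lifts to the cover defined by $\ker\tau_*$. If $X$ is a closed Riemannian manifold and $\alpha$ is Lipschitz, then $h$ is Hölder.*

**Theorem B.** *Let $\Gamma$ be any higher-rank lattice.*

1. *If $\Gamma$ acts on $M$ by homeomorphisms and one element acts as a hyperbolic automorphism, then every element acts affinely.*
2. *Let $X$ be a closed smooth manifold finitely covered by a nilmanifold. Every $C^\infty$ action of $\Gamma$ on $X$ containing an Anosov diffeomorphism is $C^\infty$ conjugate to an affine action on an infranilmanifold. If $X=M$, the affine action can be taken on $M$, with the conjugacy homotopic to the identity.*

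**Theorem C.** *Let $\Gamma$ be a higher-rank lattice, $V$ a representation of higher rank, and $B$ any Banach space with a linear isometric $\Gamma$-action. Then $H^1(\Gamma,B\otimes V)=0$.*

**What is new.** Theorem A removes both the lift and the hyperbolic element from [BRW, Theorem 1.3]. It removes both the lift and the measure from the semiconjugacy theorems of [MQ, FW]. For example, it covers all continuous actions of $\mathrm{SL}_3(\mathbb Z)$ on $\mathbb T^8$ with adjoint linear data, where every element has the eigenvalue $1$. When $M$ is a torus and $G$ has no rank-one factor, its hypothesis is necessary for the conclusion to hold for all $X$ (§5).

Theorem B removes the lift and the restriction on simple factors from [BRW, Theorem 1.7]. It removes the lift and the measure from Lee's global rigidity theorem. It also answers the question of [LM] for manifolds finitely covered by nilmanifolds. We make no claim about other manifolds.

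**Method and credit.** From [BRW] we take the idea of summing Franks-type series along generic orbits of a split torus and then using singular elements. The use of vectors that are continuous for a factor goes back to Margulis and Shalom [Sh]. There are three new ingredients.

* We work with functions modulo constants, which bypasses the lifting obstruction.
* We sum only against a highest weight vector and recover the rest from the presentation of an irreducible module. This allows zero weights.
* A recurrence argument near the periodic orbit of the hyperbolic element handles rank-one factors.

For the last step of Theorem B, from a topological to a smooth conjugacy, we quote Lee's theorem after proving that its hypotheses hold.

### 1.3 Standard facts

Fix a left-invariant Riemannian distance $d$ on $G$ and a word length $|\cdot|$ on $\Gamma$. Put $\delta(g)=d(g,\Gamma)$. We write $C$ for constants that may change from line to line.

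* **(F1)** Finite-dimensional real representations $V$ of $\Gamma$ are semisimple, by (1.1). Hence $H^1(\Gamma,V)=0$.
* **(F2)** $|\gamma|\le C\,d(e,\gamma)+C$ for all $\gamma\in\Gamma$ [LMR].
* **(F3)** The Haar measure of $\{\delta>t\}\subset\Gamma\backslash G$ decays exponentially in $t$ [KM, §5].

Facts (F2) and (F3) pass from irreducible lattices to our class by taking products and finite-index subgroups.

## 2. The vanishing theorem

Let $F$ be a rank-one factor of $G$, and write $G=F\times F'$. A vector $b$ in an isometric Banach $\Gamma$-module $B$ is **$F$-continuous** if $\gamma_nb\to b$ whenever $\mathrm{pr}_F(\gamma_n)\to e$. Measurability of $B$-valued maps is meant in Bochner's sense.

**Lemma 2.1.** *Suppose $B$ has no nonzero $F$-continuous vector. If $\psi:F\to B$ is measurable and $\psi(\mathrm{pr}_F(\gamma)x)=\gamma\psi(x)$ almost everywhere for each $\gamma$, then $\psi=0$ almost everywhere.*

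*Proof.* A dense subgroup acts ergodically on $F$, so $\|\psi\|$ is essentially constant. For $\chi\in C_c(F)$ put $b=\int\chi\psi$. Then $\gamma b=\int\chi(\mathrm{pr}_F(\gamma)^{-1}x)\psi(x)\,dx$, so $b$ is $F$-continuous. Thus $b=0$ for every $\chi$. ∎

**Proposition 2.2.** *Let $W$ be a nontrivial irreducible finite-dimensional complex representation of $G$, and let $B$ be a complex isometric Banach $\Gamma$-module. If $W$ factors through a rank-one factor $F$, assume that $B$ has no nonzero $F$-continuous vector. Then $H^1(\Gamma,\operatorname{Hom}(W,B))=0$.*

*Proof.* Let $c$ be a cocycle, so that
$$c(\gamma\gamma')w=c(\gamma)w+\gamma\big(c(\gamma')\gamma^{-1}w\big).$$
Then $\|c(\gamma)\|\le Ce^{C|\gamma|}$. Since the action on $B$ is isometric,
$$\|c(\eta')w-c(\eta)w\|=\|c(\eta^{-1}\eta')\eta^{-1}w\|.$$
By (F2), for all $g\in G$ and $\eta,\eta'\in\Gamma$,
$$\|c(\eta')w-c(\eta)w\|\le Ce^{C(d(g,\eta)+d(g,\eta'))}\,\|g^{-1}w\|.\tag{2.1}$$

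**Step 1. Limits along flats.** Let $\mathfrak a\subset\mathfrak g$ be the Lie algebra of a maximal split torus, and put
$$G_0=\Big\{g\in G:\ \sup_{H\in\mathfrak a}\ \delta(ge^H)/\sqrt{1+\|H\|}<\infty\Big\}.$$
This Borel set is left $\Gamma$-invariant. It is conull, by (F3) and Borel–Cantelli applied along a lattice in $\mathfrak a$.

For $H\in\mathfrak a$, let $W_H^+$ be the sum of the eigenspaces of $H$ with positive eigenvalue. Let $P_H$ be the connected subgroup whose Lie algebra is the sum of the eigenspaces of $\operatorname{ad}H$ with nonnegative eigenvalue. It preserves $W_H^+$. For $p\in P_H$, the elements $e^{-kH}pe^{kH}$ with $k\ge0$ stay bounded, locally uniformly in $p$.

For $g\in G_0$ choose $\eta_k\in\Gamma$ with $d(\eta_k,ge^{kH})=o(k)$, and define
$$L_{g,H}(w)=\lim_{k\to\infty}c(\eta_k)(gw),\qquad w\in W_H^+ .$$
By (2.1), consecutive terms differ by at most $e^{o(k)}\|e^{-kH}w\|$, so the limit exists. The same bound shows that it does not depend on the choice of $\eta_k$. It is linear in $w$. It is measurable in $g$, since $\eta_k$ can be chosen as a Borel function of $g$.

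The sequence $\eta_k$ also serves for $gp$ when $p\in P_H$, and $\gamma\eta_k$ serves for $\gamma g$. Therefore
$$L_{gp,H}(w)=L_{g,H}(pw)\qquad(p\in P_H;\ g,gp\in G_0),\tag{2.2}$$
$$L_{\gamma g,H}(w)=\gamma L_{g,H}(w)+c(\gamma)(\gamma gw).\tag{2.3}$$

Choose a Cartan subalgebra of $\mathfrak g_{\mathbb C}$ containing $\mathfrak a$, with compatible orderings of the roots and the restricted roots. Let $w_0\in W$ be a highest weight vector, and let $\lambda\in\mathfrak a^*$ be its restricted weight. All restricted weights lie in the convex hull of the Weyl orbit of $\lambda$. So a factor of $G$ acts trivially if $\lambda$ vanishes on its part of $\mathfrak a$. In particular $\lambda\neq0$. Put
$$\phi(g)=L_{g,H}(w_0),\qquad\text{where }\lambda(H)>0 .$$

This does not depend on $H$. Indeed, suppose also $\lambda(H')>0$. Apply (2.1) to lattice points nearest to $g\exp((k-j)H+jH')$ for $j=0,\dots,k$. The $k$ successive differences add up to at most $k\,e^{o(k)}e^{-k\min(\lambda(H),\lambda(H'))}$, which tends to $0$.

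**Step 2. Reduction.** It suffices to prove the following for all finite families $t_j\in\mathbb C$ and $g_j\in G$:
$$\sum_j t_jg_jw_0=0\quad\Longrightarrow\quad\sum_jt_j\phi(gg_j)=0\ \text{ for a.e. }g.\tag{$*$}$$

Assume $(*)$. Choose a basis $g_1w_0,\dots,g_nw_0$ of $W$, and write $xw_0=\sum t_j(x)g_jw_0$ for $x\in G$. By Fubini, there is a $g$ such that $\phi(gx)=\sum t_j(x)\phi(gg_j)$ for almost every $x$. Hence there is $T\in\operatorname{Hom}(W,B)$ with $\phi(y)=T(yw_0)$ for almost every $y$.

The vectors $yw_0$, with $y$ in a conull set, span $W$. So (2.3) gives $c(\gamma)=T-\gamma T\gamma^{-1}$, and $c$ is a coboundary.

**Step 3. The rank-one case.** Suppose $W$ factors through a rank-one factor $F$. Take $H\in\mathfrak a\cap\operatorname{Lie}F$ with $\lambda(H)>0$. Then $F'\subset P_H$, so (2.2) shows that $\phi$ is essentially right $F'$-invariant.

Given a relation as in $(*)$, put $\psi(g)=\sum t_j\phi(gg_j)$. Since $F'$ is normal, $\psi$ descends to a measurable function on $F$. By (2.3) and the relation, $\psi(\gamma g)=\gamma\psi(g)$. Lemma 2.1 gives $(*)$.

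From now on, assume that $W$ does not factor through a rank-one factor.

**Step 4. The function $\phi$ is locally essentially bounded.** For a simple restricted root $\beta$, let $H_\beta\in\mathfrak a$ be the element on which $\beta$ vanishes and every other simple restricted root equals $1$.

We claim that $\lambda(H_\beta)>0$. Since $\lambda$ is dominant, it is a nonnegative combination of simple restricted roots. If the claim fails, $\lambda$ is a positive multiple of $\beta$. Dominance then forces $\beta$ to be orthogonal to all other simple restricted roots. So $\beta$ belongs to a rank-one factor and all other factors act trivially, which we have excluded.

Write $P_\beta=P_{H_\beta}$. By (2.2),
$$\phi(gp)=L_{g,H_\beta}(pw_0)\qquad(p\in P_\beta;\ g,gp\in G_0).\tag{2.4}$$

Let $\nu_\beta$ be normalized Haar measure on a relatively compact open neighbourhood of $e$ in $P_\beta$. There is $\epsilon>0$ such that, for every $\beta$ and every linear map $\ell:W^+_{H_\beta}\to B$,
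$$\nu_\beta\{p:\ \|\ell(pw_0)\|\ge\epsilon\|\ell(w_0)\|\}\ge\epsilon .\tag{2.5}$$
To see this, use Hahn–Banach to reduce to scalar $\ell$. The functions $f(p)=\ell(pw_0)$ then form a finite-dimensional space, so $\|f\|_\infty\le C\|f\|_1$ with respect to $\nu_\beta$. Hence $|f|\ge\|f\|_\infty/(2C)$ on a set of measure at least $1/(2C)$.

The groups $P_\beta$ generate $G$. By Sard's theorem, some product map $P_{\beta_1}\times\dots\times P_{\beta_r}\to G$ is a submersion at some point. Being analytic, it is a submersion almost everywhere. So the compactly supported probability measure $\nu=\nu_{\beta_1}*\dots*\nu_{\beta_r}$ is absolutely continuous.

For almost every $g$, all partial products $gp_1\cdots p_j$ lie in $G_0$ almost surely. Applying (2.4) and (2.5) successively $r$ times gives
$$\nu\{x:\ \|\phi(gx)\|\ge\epsilon^r\|\phi(g)\|\}\ge\epsilon^r\qquad\text{for a.e. }g .$$

Let $K\subset G$ be compact. The Haar measure of $\{y\in K\cdot\operatorname{supp}\nu:\|\phi(y)\|\ge R\}$ tends to $0$ as $R\to\infty$. By absolute continuity, for large $R$ we have $\nu\{x:\|\phi(gx)\|\ge R\}<\epsilon^r$ for all $g\in K$. Therefore $\|\phi\|\le R\epsilon^{-r}$ almost everywhere on $K$.

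**Step 5. Proof of $(*)$.** For $\chi\in C_c^\infty(G)$, Step 4 lets us define the smooth function
$$\phi_\chi(g)=\int\chi(x)\phi(xg)\,dx .$$
If $\sum t_jp_jw_0=0$ with all $p_j\in P_\beta$, then (2.4) gives $\sum t_j\phi_\chi(gp_j)=0$ for every $g$. So $\phi_\chi(gp)$ is a linear function of $pw_0$ for $p\in P_\beta$.

Let the enveloping algebra $\mathcal U(\mathfrak g_{\mathbb C})$ act by left-invariant differential operators. It follows that $D\phi_\chi=0$ whenever $D\in\mathcal U(\mathfrak p_{\beta,\mathbb C})$ and $Dw_0=0$.

In terms of Chevalley generators $e_i,h_i,f_i$, the annihilator of $w_0$ is the left ideal generated by
$$e_i,\qquad h_i-n_i,\qquad f_i^{\,n_i+1},$$
where $h_iw_0=n_iw_0$ [Hu, §21.4]. Each simple root of $\mathfrak g_{\mathbb C}$ restricts to zero or to a simple restricted root. So each of these generators lies in some $\mathcal U(\mathfrak p_{\beta,\mathbb C})$, and the whole annihilator kills $\phi_\chi$.

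Thus $S(Dw_0)=D\phi_\chi$ defines a $\mathfrak g$-equivariant linear map $S:W\to C^\infty(G,B)$. For fixed $w$, the function $g\mapsto S(g^{-1}w)(g)$ has zero derivative, so it is constant. Hence $\phi_\chi(g)=S(gw_0)(e)$ is a linear function of $gw_0$. This proves $(*)$ for every $\phi_\chi$, and therefore for $\phi$. ∎

**Proof of Theorem C.** Restriction to a finite-index subgroup is injective on $H^1$, by averaging. So we may assume that (1.1) holds on $\Gamma$. Then $V_{\mathbb C}=\bigoplus_jW_j^*\otimes E_j$, where the $W_j$ are irreducible $G$-modules and the $E_j$ are finite-dimensional unitary $\Gamma$-modules. Hence
$$B\otimes_{\mathbb R} V_{\mathbb C}=\bigoplus_j\operatorname{Hom}(W_j,\,B\otimes_{\mathbb R}E_j).\tag{2.6}$$
Each $B\otimes_{\mathbb R}E_j$ is an isometric module in the injective tensor norm. Proposition 2.2 applies to every summand. ∎

## 3. Proof of Theorem A

Let $\hat X\to X$ be the cover defined by $\ker\tau_*$, with $\Lambda$ acting on the right. Each individual $\alpha(\gamma)$ has lifts to $\hat X$. A lift $f$ satisfies $f(x\lambda)=f(x)\theta_f(\lambda)$ for an automorphism $\theta_f$ of $\Lambda$, which extends uniquely to $N$.

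Call a continuous map $\hat h:\hat X\to N$ *equivariant* if $\hat h(x\lambda)=\hat h(x)\lambda$ for all $\lambda\in\Lambda$. The map $\tau$ has an equivariant lift. Any two equivariant maps differ by left multiplication by an element of $C(X,N)$, so all of them descend to maps homotopic to $\tau$.

Given $\hat h$, the function $c_f(x)=\hat h(fx)\,\theta_f(\hat h(x))^{-1}$ descends to $X$ and satisfies
$$c_{ff'}(x)=c_f(f'x)\,\theta_f(c_{f'}(x)).\tag{3.1}$$
For a deck transformation $f(x)=x\mu$ we have $\theta_f(n)=\mu^{-1}n\mu$ and $c_f\equiv\mu$. We say that $\hat h$ **linearizes** $f$ if $c_f$ is constant.

Let $\Gamma$ act on $C(X,V_i)$ by $\gamma v=\rho_i(\gamma)\,v\circ\alpha(\gamma)^{-1}$. The constant functions form a submodule, which we denote by $V_i$.

**Lemma 3.1.** *Suppose $H^1(\Gamma,C(X,V_i)/V_i)=0$ for all $i$. Then some equivariant $\hat h$ linearizes all lifts of all $\alpha(\gamma)$. It descends to a map intertwining $\alpha$ with an affine action.*

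*Proof.* Suppose that all $c_f$ are constant modulo $N^i$. This is trivially true for $i=1$. In $N/N^{i+1}$, write $c_f$ as a constant times a function $z_f$ with values in the central subgroup $V_i$. The class $[z_f]$ modulo constants is well defined. If $f$ lifts $\alpha(\gamma)$, then (3.1) gives
$$[z_{ff'}]=[z_f\circ f'+\rho_i(\gamma)z_{f'}].$$
The class vanishes for deck transformations, so $[z_f]$ depends only on $\gamma$. Thus $\gamma\mapsto[z_f\circ\alpha(\gamma)^{-1}]$ is a cocycle with values in $C(X,V_i)/V_i$.

By hypothesis there is $v\in C(X,V_i)$ such that $z_f+v\circ\alpha(\gamma)-\rho_i(\gamma)v$ is constant for every $f$. Lift $v$ to $\tilde v\in C(X,N^i)$ and replace $\hat h$ by $\tilde v\hat h$. Now all $c_f$ are constant modulo $N^{i+1}$. After finitely many steps they are constant.

Put $A_f(n)=c_f\theta_f(n)$. Then $\hat h\circ f=A_f\circ\hat h$ and $A_{ff'}=A_fA_{f'}$. Deck transformations correspond to right translations by $\Lambda$. So the $A_f$ descend to an affine action of $\Gamma$ on $M$. ∎

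**Lemma 3.2.** *Every affine action of a higher-rank lattice on $M$ has a finite orbit.*

*Proof.* Suppose a finite-index subgroup $\Gamma'$ fixes a point of $N/N^i\Lambda$. The fibre over this point in $N/N^{i+1}\Lambda$ is a torus $T$ covered by $V_i$, and $\Gamma'$ acts affinely on it.

The translation part of this action lies in the compact abelian Lie group $Z^1(\Gamma',T)$, whose Lie algebra is $Z^1(\Gamma',V_i)$. By (F1), the identity component consists of coboundaries. So for some $q\ge1$, the translation part multiplied by $q$ is a coboundary. After a change of origin, the translation part takes values in the $q$-torsion of $T$. The new origin has a finite orbit. Now use induction on $i$. ∎

**Proof of Theorem A.** We have $C(X,V_i)/V_i=(C(X)/\mathbb R)\otimes V_i$. So Theorem C and Lemma 3.1 give $\hat h$, $h$ and $\alpha_0$.

By Lemma 3.2, after multiplying $\hat h$ on the left by a constant, a finite-index subgroup $\Gamma'$ fixes $e\Lambda$ under $\alpha_0$. For each $\gamma\in\Gamma'$, there is then exactly one lift $f$ of $\alpha(\gamma)$ with $A_f(e)=e$. These lifts form an action, and for them $A_f=\theta_f$.

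For the Hölder statement, put $v(x,x')=\log(\hat h(x)\hat h(x')^{-1})\in\mathfrak n$. This function is invariant under the diagonal action of $\Lambda$, so it is bounded on pairs at distance at most $1$. It satisfies
$$v(fx,fx')=\operatorname{Ad}(c_f)D\theta_f\;v(x,x').$$
The operators $\operatorname{Ad}(c_f)D\theta_f$ define a representation of $\Gamma$ with graded pieces $V_i$, so no nonzero vector has a bounded orbit.

By compactness of the unit sphere, there is a finite set $S\subset\Gamma$ such that each vector has its norm at least doubled by some element of $S$. Let $L>1$ be a Lipschitz constant for $\alpha(S)$. If $x$ and $x'$ are within distance $L^{-n}$, applying $n$ suitable elements of $S$ gives $2^n\|v(x,x')\|\le C$. So $h$ is Hölder. ∎

We shall also need the usual uniqueness statement.

**Lemma 3.3.** *Let $\theta$ be a hyperbolic automorphism of $M$. An equivariant map $\hat h:N\to N$ that linearizes $\theta$ is a left translation.*

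*Proof.* Write $\hat h(x)=w(x)x$ with $w\in C(M,N)$. Then $w(\theta x)=c_\theta\,\theta(w(x))$. So every element $w(x)^{-1}w(x')$ has a bounded two-sided $\theta$-orbit, and is therefore trivial. ∎

## 4. Proof of Theorem B

Let $\alpha$ be an action of $\Gamma$ on $M$ by homeomorphisms, with $\alpha(\gamma_0)$ a hyperbolic automorphism. In §§4.1–4.3 we assume that the decompositions $\rho_i=\pi_i\kappa_i$ of (1.1) hold on all of $\Gamma$. Each $\pi_i(\gamma_0)$ is then hyperbolic. Our aim is to verify the extra hypothesis of Proposition 2.2.

Let $e^{H_0}$ be the hyperbolic part of $\gamma_0$ in the real Jordan decomposition, and choose $\mathfrak a$ containing $H_0$. Put $P^\pm=P_{\pm H_0}$, with unipotent radicals $U^\pm$. The $k$-th powers of an elliptic or unipotent element lie within $O(\log(2+|k|))$ of $e$. Hence, uniformly for $p$ in compact subsets of $P^\pm$,
$$d(e,\gamma_0^{-k}p\gamma_0^k)\le C\log(2+|k|)\qquad(\pm k\ge0).\tag{4.1}$$

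### 4.1 Mixing and recurrence

Call a sequence of homeomorphisms $A_n$ of $M$ **escaping** if $A_n^*\xi\to\infty$ for every nonzero $\xi\in H^1(M,\mathbb Z)$. Let $m$ be the Haar probability measure on $M$.

**Lemma 4.1.** *If $A_n$ is an escaping sequence of affine maps, then $b\circ A_n\to\int b\,dm$ weakly for every $b\in L^2(M,m)$.*

*Proof.* We use the following consequence of the Green–Tao equidistribution theorem [GT, Theorem 2.9]. Let $N'/\Lambda'$ be a nilmanifold, $f$ a Lipschitz function on it, and $\epsilon>0$. Identify $H^1(N'/\Lambda',\mathbb Z)$ with the continuous homomorphisms $N'\to\mathbb R$ that are integral on $\Lambda'$. There is a finite set $\Xi$ of nonzero classes with this property: if $y\in N'$ and $\xi(y)\notin\mathbb Z$ for all $\xi\in\Xi$, then along every orbit of translation by $y$, the Birkhoff averages of $f$ are eventually within $\epsilon$ of its Haar integral.

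Apply this to $M\times M$. The measure $(\mathrm{id},A_n)_*m$ is invariant under the graph of an automorphism of $N$. A class $(\xi,\xi')\ne0$ restricts to this graph as $\xi+A_n^*\xi'$, which is nonzero for large $n$. So for large $n$ the graph contains an element $y$ as above. The integral of $f$ against $(\mathrm{id},A_n)_*m$ is then within $\epsilon$ of its Haar integral. Thus $(\mathrm{id},A_n)_*m\to m\times m$, which proves the lemma. ∎

**Lemma 4.2.** *Let $F$ be a rank-one factor. Let $\Omega\subset G$ be a Borel set meeting every neighbourhood of $e$ in positive measure. Then there are $g_n,g_n'\in\Omega$ tending to $e$, $\gamma_n\in\Gamma$ and $a_n\in\exp\mathfrak a$ such that*
$$g_n'=\gamma_ng_na_n,\qquad \mathrm{pr}_F(\gamma_n)\to e,\qquad \alpha(\gamma_n)\text{ is escaping.}$$

*Proof.* Choose $a\in F'\cap\exp\mathfrak a$ that is nontrivial in every factor of $F'$. It acts ergodically on $\Gamma'\backslash G$ for every finite-index subgroup $\Gamma'$. Indeed, an $a$-invariant $L^2$ function is $F'$-invariant by the Mautner phenomenon, and $\Gamma'$ projects densely to $F$.

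Let $\Xi_n$ be the set of nonzero classes in $H^1(M,\mathbb Z)$ of norm at most $n$. By hyperbolicity, some power $\eta$ of $\gamma_0$ satisfies $\alpha(\eta)^*\Xi_n\cap\Xi_n=\emptyset$. Choose $q$ so that these two sets remain disjoint modulo $q$. Let $\Gamma'$ be the kernel of the action on $H^1(M,\mathbb Z)\otimes\mathbb Z/q$.

Let $\Omega_n$ be the part of $\Omega$ within distance $1/n$ of $e$. By ergodicity, $\Gamma'\eta\,\Omega_na^j$ meets $\Omega_n$ for some $j$. This gives $g_n'=\gamma_ng_na^j$ with $g_n,g_n'\in\Omega_n$ and $\gamma_n\in\Gamma'\eta$. Then $\alpha(\gamma_n)^*\Xi_n\cap\Xi_n=\emptyset$, and $\mathrm{pr}_F(\gamma_n)=\mathrm{pr}_F(g_n'g_n^{-1})\to e$. ∎

**Lemma 4.3.** *For some $R\ge1$, the set*
$$\Omega=\{g\in G:\ d(e,g)\le1,\ \ \delta(g\gamma_0^k)\le R\sqrt{1+|k|}\ \text{ for all }k\in\mathbb Z\}$$
*meets every neighbourhood of $e$ in positive measure.*

*Proof.* Let $\Sigma^-_R$ be the set of $u\in U^-$ with $\delta(u\gamma_0^k)\le R\sqrt{1+k}$ for all $k\ge0$. By (F3) and Borel–Cantelli, almost every $g\in G$ satisfies such a bound for some $R$. By (4.1) and Fubini on the open set $U^-P^+$, so does almost every $u\in U^-$. Hence some $\Sigma^-_{R_0}$ contains a bounded set $\Sigma$ of positive measure.

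The sets $\gamma_0^n\Sigma\gamma_0^{-n}$, $n\geq0$, shrink to $e$. For $u\in\Sigma$ and $k\ge0$,
$$\delta(\gamma_0^nu\gamma_0^{-n}\gamma_0^k)=\delta(u\gamma_0^{k-n}).$$
For $k\ge n$ this is at most $R_0\sqrt{1+k}$. For $k<n$ it is at most $d(e,\gamma_0^{n-k}u\gamma_0^{k-n})\le C$. So a single set $\Sigma^-_{R_1}$ has positive measure in every neighbourhood of $e$ in $U^-$. Negative times give an analogous set $\Sigma^+_{R_1}\subset U^+$, after increasing $R_1$.

Near $e$, write $g=u^-p^+=u^+p^-$ with $u^\pm\in U^\pm$ and $p^\pm\in P^\pm$. The map $g\mapsto(u^-,u^+)$ is a submersion at $e$. So the preimage of $\Sigma^-_{R_1}\times\Sigma^+_{R_1}$ has positive measure in every neighbourhood of $e$. By (4.1), its part near $e$ lies in $\Omega$ when $R$ is large. ∎

Fix this set $\Omega$.

### 4.2 Non-stationary semiconjugacies

**Lemma 4.4.** *There are continuous maps $h_g:M\to M$ for $g\in\Omega$, homotopic to the identity, with the following properties.*

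*(a) $h_g\to\mathrm{id}$ uniformly as $g\to e$.*

*(b) If $g,g'\in\Omega$ and $g'=\gamma ga$ with $\gamma\in\Gamma$ and $a\in\exp\mathfrak a$, then $h_{g'}\circ\alpha(\gamma)=A\circ h_g$ for some affine map $A$.*

*Proof.* **Lifts.** For $u\in C(M,N)$ put $|u|=\sup\|\log u\|$. Fix lifts to $N$ of the maps by which the generators of $\Gamma$ act. Let $\hat\gamma$ be their product along a shortest word for $\gamma$. As the only exception, for $\gamma=\gamma_0^{-1}$ take the lift that is an automorphism. These lifts need not form an action.

Write $\hat\gamma(x)=c_\gamma(x)\theta_\gamma(x)$ with $c_\gamma\in C(M,N)$ and $\theta_\gamma\in\operatorname{Aut}(\Lambda)$. Since $N$ is nilpotent, a product of $n$ elements of size at most $t$ has size at most polynomial in $nt$. So (3.1) gives
$$|c_\gamma|+\|D\theta_\gamma^{\pm1}\|\le Ce^{C|\gamma|}.\tag{4.2}$$

Call a sequence indexed by $k\in\mathbb Z$ **slow** if its norms are at most $Ce^{C\sqrt{|k|}}$. Slowness in $C(M,N)$ is preserved by products, inverses, precomposition with arbitrary maps, and application of a slow sequence of automorphisms.

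**Hyperbolicity.** Let $g\in\Omega$. Choose $\eta_k\in\Gamma$ with
$$\eta_k=g\gamma_0^kr_k,\qquad d(e,r_k)\le R\sqrt{1+|k|},$$
taking $\eta_k=\gamma_0^k$ whenever $d(\gamma_0^k,g\gamma_0^k)\le1$. In particular $\eta_0=e$.

Put $s_k=\eta_{k+1}^{-1}\eta_k$, and write $f_k,c_k,\theta_k$ for $\hat s_k,c_{s_k},\theta_{s_k}$. By (F2) and (4.2), the sequences $c_k$ and $\theta_k^{\pm1}$ are slow, with constants independent of $g$.

Fix $i$, and put
$$\rho_{k,l}=\rho_i(\eta_k^{-1}\eta_l)=\pi_i(r_k)^{-1}\pi_i(\gamma_0)^{l-k}\pi_i(r_l)\,\kappa_i(\eta_k^{-1}\eta_l).$$
Let $Q^+$ and $Q^-$ be the spectral projections of $\pi_i(\gamma_0)$ onto its contracting and expanding subspaces, respectively. Put $Q_l^\pm=\pi_i(r_l)^{-1}Q^\pm\pi_i(r_l)$. Since $\kappa_i$ is bounded and commutes with $\pi_i$, we have $Q_k^\pm\rho_{k,l}=\rho_{k,l}Q_l^\pm$ and
$$\|\rho_{k,l}Q_l^\pm\|\le Ce^{C\sqrt{|k|}+C\sqrt{|l|}-\epsilon|l-k|}\qquad(\pm(l-k)\ge0).\tag{4.3}$$
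The constants $C$ and $\epsilon>0$ are independent of $g$. This has the following consequence.

> (†) A slow sequence $y_k\in N$ with $y_{k+1}=\theta_k(y_k)$ is trivial.

Indeed, suppose the $y_k$ lie in $N^i$, with images $\bar y_k\in V_i$. Then $Q_0^\pm\bar y_0=\rho_{0,l}Q_l^\pm\bar y_l$, which tends to $0$ as $l\to\pm\infty$. So the $y_k$ lie in $N^{i+1}$, and (†) follows by induction.

**Construction.** We seek a slow sequence $u_k\in C(M,N)$ such that the maps $h_k(x)=u_k(x)x$ satisfy
$$h_{k+1}\circ f_k=\theta_k\circ h_k .\tag{4.4}$$
Equivalently, the errors $z_k=\theta_k(u_k)^{-1}\,(u_{k+1}\circ f_k)\,c_k$ must be trivial.

Start with $u_k=e$. Suppose $u_k$ is slow and the errors take values in $N^i$, with images $\bar z_k\in C(M,V_i)$. Define
$$v_k=\sum_{l\ge k}\rho_{k,l+1}Q^+_{l+1}\,\bar z_l\circ\alpha(\eta_l^{-1}\eta_k)-\sum_{l<k}\rho_{k,l+1}Q^-_{l+1}\,\bar z_l\circ\alpha(\eta_l^{-1}\eta_k).$$
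By (4.3) and the inequality $\sqrt{|l|}\le\sqrt{|k|}+\sqrt{|l-k|}$, these series converge uniformly and $v_k$ is slow. Comparing terms gives
$$\rho_i(s_k)v_k-v_{k+1}\circ f_k=\bar z_k .$$
Lift $v_k$ to $\tilde v_k\in C(M,N^i)$ using a fixed linear section and the exponential map, and replace $u_k$ by $\tilde v_ku_k$. The new errors take values in $N^{i+1}$. After finitely many steps, (4.4) holds. Let $h_g$ be the map of $M$ induced by $h_0$.

**Proof of (a).** All the slowness constants above are independent of $g\in\Omega$. For each fixed $k$ we have $s_k=\gamma_0^{-1}$, and hence $c_k=e$, once $g$ is close enough to $e$. Apply dominated convergence to the series for $v_k$. At each stage of the construction, it shows that $|u_k|\to0$ and $|z_k|\to0$ as $g\to e$, for each fixed $k$. This proves (a).

**Proof of (b).** Use primes for the objects attached to $g'$, and put $\zeta_k=(\eta_k')^{-1}\gamma\eta_k$. Then $\zeta_0=\gamma$ and $s_k'\zeta_k=\zeta_{k+1}s_k$. Since $a\in P^+\cap P^-$, (4.1) and (F2) give $|\zeta_k|=O(\sqrt{1+|k|})$. By (4.2), the equivariant maps
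$$h_k''=\theta_{\zeta_k}^{-1}\circ h_k'\circ\hat\zeta_k$$
have the form $h_k''(x)=w_k(x)h_k(x)$ for a slow sequence $w_k\in C(M,N)$.

The lifts $\hat\zeta_{k+1}f_k$ and $f_k'\hat\zeta_k$ differ by a deck transformation. Deck transformations are affine maps of $N$ and commute with $h'_{k+1}$. So (4.4) for $g'$ shows that $h_{k+1}''\circ f_k$ is an affine map composed with $h_k''$. By equivariance, the automorphism part of that affine map is $\theta_k$. Thus
$$h_{k+1}''(f_kx)=t_k\,\theta_k(h_k''(x))$$
for some constants $t_k\in N$. Comparing with (4.4) gives $w_{k+1}(f_kx)=t_k\theta_k(w_k(x))$.

Take any two sequences with $x_{k+1}=f_kx_k$ and $x'_{k+1}=f_kx'_k$. Then $y_k=w_k(x_k)^{-1}w_k(x_k')$ satisfies the hypothesis of (†), so it is trivial. Hence $w_0$ is constant, and $h_0'(\hat\gamma x)=\theta_\gamma(w_0h_0(x))$. This proves (b). ∎

### 4.3 There are no continuous vectors

**Proposition 4.5.** *Let $F$ be a rank-one factor, and let $\sigma$ be a unitary representation of $\Gamma$ on a finite-dimensional space $E$. Then $C(M,E)/E$ has no nonzero $F$-continuous vector.*

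*Proof.* Let $b\in C(M,E)$ represent an $F$-continuous vector, with $\int b\,dm=0$. Apply Lemma 4.2 to $\Omega$. There are constants $e_n\in E$ with
$$b\circ\alpha(\gamma_n)-\sigma(\gamma_n)b-e_n\to0\quad\text{uniformly.}$$

By Lemma 4.4, $h_{g_n'}\circ\alpha(\gamma_n)=A_n\circ h_{g_n}$ with $A_n$ affine. The sequence $A_n$ is escaping, because $A_n$ is homotopic to $\alpha(\gamma_n)$. Since $h_{g_n}$ and $h_{g_n'}$ tend uniformly to the identity,
$$\big(b\circ A_n-\sigma(\gamma_n)b-e_n\big)\circ h_{g_n}\to0\quad\text{uniformly.}$$

Each $h_{g_n}$ has degree one and is therefore onto. So $b\circ A_n-\sigma(\gamma_n)b-e_n\to0$ uniformly. Integrating gives $e_n\to0$.

Along a subsequence, $\sigma(\gamma_n)$ converges to a unitary operator $\sigma_\infty$, and $b\circ A_n\to\sigma_\infty b$. But $b\circ A_n\to0$ weakly by Lemma 4.1. Hence $b=0$. ∎

### 4.4 Proof of Theorem B(1)

Choose a finite-index subgroup $\Gamma_0$ on which (1.1) holds for every $\rho_i$. It contains a positive power of $\gamma_0$, so Proposition 4.5 applies to it.

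Decompose the complexification of $C(M,V_i)/V_i$ as in (2.6). Its summands are $\operatorname{Hom}(W_j,C(M,E_j)/E_j)$. No $W_j$ is trivial, by hyperbolicity. Propositions 2.2 and 4.5 show that $H^1$ with coefficients in $C(M,V_i)/V_i$ vanishes for $\Gamma_0$, and hence for $\Gamma$.

Lemma 3.1 gives an equivariant map $\hat h$ that linearizes the whole action. By Lemma 3.3 it is a translation. So $\alpha$ is affine. ∎

### 4.5 Proof of Theorem B(2)

We quote two results.

**Franks–Manning** [Fr, Man]. An Anosov diffeomorphism of $M$ is conjugate to a hyperbolic automorphism by a homeomorphism homotopic to the identity.

**Lee** [Le, Theorem B of the arXiv version], building on [BRW, RW]. Let $\Gamma\subset G$ be a lattice projecting densely to each rank-one factor. Let $\alpha$ be a $C^\infty$ action on $M$ that lifts to $N$ and contains an Anosov diffeomorphism. Suppose $\alpha$ preserves an ergodic probability measure of full support. Suppose also that, for each rank-one factor $F$, the complement $F'$ acts ergodically on the suspension $\Gamma\backslash(G\times M)$. Then, at least on a finite-index subgroup, $\alpha$ is $C^\infty$ conjugate to an action by automorphisms.

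First let $X=M$. Let $h$ be a Franks–Manning conjugacy from the Anosov element $\alpha(\gamma_0)$ to an automorphism $\theta$. By part (1), $\alpha_0=h\alpha h^{-1}$ is affine. To show that $h$ is smooth, we verify Lee's hypotheses.

By Lemma 3.2, a finite-index subgroup $\Gamma'$ has a fixed point, so its action lifts to $N$. After a translation, $\alpha_0(\Gamma')$ is a group of automorphisms. By Selberg's lemma we may assume that this group is torsion-free. The finite kernel of $\Gamma'\to G$ then acts trivially, so we may regard $\Gamma'$ as a lattice in $G$.

The measure $(h^{-1})_*m$ is invariant and has full support. It is ergodic, because $m$ is ergodic for every nonzero power of $\theta$.

Let $F$ be a rank-one factor. Lemma 4.2 with $\Omega=G$, together with Lemma 4.1, shows that the mean-zero space $L^2_0(M,m)$ has no nonzero $F$-continuous vector for $\alpha_0|_{\Gamma'}$. Now take a bounded $F'$-invariant function on the suspension. Its fibrewise mean is constant, because $\Gamma'$ projects densely to $F$. After subtracting this constant, the function defines a measurable equivariant map $F\to L^2_0(M,m)$. This map vanishes by Lemma 2.1. So $F'$ acts ergodically.

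Lee's theorem now gives a diffeomorphism $h_1$ conjugating some $\alpha(\gamma_0^j)$, $j\ge1$, to an automorphism. After composing with an automorphism, $h_1$ is homotopic to the identity. Then $h_1h^{-1}$ has an equivariant lift that linearizes $\theta^j$. By Lemma 3.3 it is a translation. So $h$ is a $C^\infty$ diffeomorphism.

For general $X$, choose a nilmanifold cover $M\to X$ corresponding to a characteristic finite-index subgroup of $\pi_1X$. Let $D$ be its deck group. The pairs consisting of an element $\gamma$ and a lift of $\alpha(\gamma)$ to $M$ form an extension of $\Gamma$ with kernel $D$. This extension is again a higher-rank lattice, and its action contains an Anosov element.

By the case already proved, a diffeomorphism $h$ makes this action affine. In particular, $hDh^{-1}$ is a finite group of affine maps acting freely. So $h$ descends to a smooth conjugacy from $\alpha$ to an affine action on the infranilmanifold $M/hDh^{-1}$. ∎

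## 5. The hypothesis of Theorem A

**Bounded orbits must be excluded.** Let $G$ be nontrivial, and let $\rho:\Gamma\to\mathrm{GL}_n(\mathbb Z)$ be any representation whose space $V_0$ of vectors with bounded orbit is nonzero. Then $V_0$ has an invariant inner product and, by (F1), an invariant complement.

Let $S$ be the unit sphere of $V_0\oplus\mathbb R$, and let $Y$ be the full flag manifold of $G$. Let $J(g,y)$ be the logarithm of the Jacobian of $g$ at $y\in Y$, for a volume invariant under a maximal compact subgroup. By the Cartan decomposition, $\sup_y|J(g,y)|\to\infty$ as $g\to\infty$. On $X=\mathbb T^n\times S\times Y$ define
$$\alpha(\gamma)(x,(v,t),y)=\big(\rho(\gamma)(x+J(\gamma,y)v),\ (\rho(\gamma)v,t),\ \gamma y\big).$$
This is a smooth action with linear data $\rho$, where $\tau$ is the first projection.

Suppose that $\tau+u$, with $u\in C(X,\mathbb R^n)$, intertwines $\alpha$ with an affine action. Then for each $\gamma$ the function
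$$J(\gamma,y)\rho(\gamma)v+u\circ\alpha(\gamma)-\rho(\gamma)u$$
is constant on $X$. Project to $V_0$, and compare points with $v=0$ to points with $\|v\|=1$. This bounds $J$ on $\Gamma\times Y$, a contradiction.

**Rank-one constituents cannot be allowed for general $X$.** Let $\Gamma=\mathrm{SL}_2(\mathbb Z[\sqrt2])$ act by $\rho$ on $\mathbb T^4=(\mathbb R^2\oplus\mathbb R^2)/\mathbb Z[\sqrt2]^2$. Let $F=\mathrm{SL}_2(\mathbb R)$ be the first factor, let $\Delta\subset F$ be a torsion-free cocompact lattice, and put $Y=F/\Delta$.

An Euler characteristic count gives $H^1(\Delta,\mathbb R^2)\ne0$. So $\Delta$ has an affine action on $\mathbb R^2$ with the standard linear part and no fixed point. Inducing it to $F$ and choosing a continuous section gives an action
$$g(v,y)=(gv+z(g,y),\,gy)$$
on $\mathbb R^2\times Y$ with no invariant section. Let $\Gamma$ act on $\mathbb T^4\times Y$ by $(x,y)\mapsto(\rho(\gamma)x+(z(\gamma,y),0),\gamma y)$.

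Suppose $x+u(x,y)$ intertwines this action with an affine one. Let $\bar u(y)$ be the average over $\mathbb T^4$ of the first $\mathbb R^2$-component of $u$. Then $z(\gamma,y)+\bar u(\gamma y)-\gamma\bar u(y)$ is independent of $y$, so it is a coboundary by (F1). After adding a constant, $-\bar u$ is a continuous section invariant under $\Gamma$, and hence under $F$. This is a contradiction.

We do not claim that the hypothesis of Theorem A is necessary in the special case $X=M$.

## References

* [BRW] A. Brown, F. Rodriguez Hertz, Z. Wang, *Global smooth and topological rigidity of hyperbolic lattice actions*, Ann. of Math. 186 (2017), 913–972; arXiv:1512.06720.
* [Fr] J. Franks, *Anosov diffeomorphisms*, Proc. Sympos. Pure Math. 14 (1970).
* [FW] D. Fisher, K. Whyte, *Continuous quotients for lattice actions on compact spaces*, Geom. Dedicata 87 (2001); arXiv:math/0405273.
* [GT] B. Green, T. Tao, *The quantitative behaviour of polynomial orbits on nilmanifolds*, Ann. of Math. 175 (2012).
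* [Hu] J. Humphreys, *Introduction to Lie Algebras and Representation Theory*, Springer, 1972.
* [KM] D. Kleinbock, G. Margulis, *Logarithm laws for flows on homogeneous spaces*, Invent. Math. 138 (1999).
* [Le] H. Lee, *Rigidity theorems for higher rank lattice actions*, Geom. Funct. Anal. 34 (2024); arXiv:2002.02485.
* [LM] H. Lee, A. Maldonado, *On the classification of volume-preserving Anosov actions by higher-rank lattices*, arXiv:2611.36597.
* [LMR] A. Lubotzky, S. Mozes, M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).
* [Man] A. Manning, *There are no new Anosov diffeomorphisms on tori*, Amer. J. Math. 96 (1974).
* [Mar] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.
* [MQ] G. Margulis, N. Qian, *Rigidity of weakly hyperbolic actions of higher real rank semisimple Lie groups and their lattices*, Ergodic Theory Dynam. Systems 21 (2001).
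* [RW] F. Rodriguez Hertz, Z. Wang, *Global rigidity of higher rank abelian Anosov algebraic actions*, Invent. Math. 198 (2014).
* [Sh] Y. Shalom, *Rigidity of commensurators and irreducible lattices*, Invent. Math. 141 (2000).
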